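# The spectrum of the $\mathfrak{gl}_n$ XXX and XXZ chains and characteristic cycles of Schubert varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the joint spectrum, with multiplicities, of the transfer matrices of $Y(\mathfrak{gl}_n)$ and $U_q(\widehat{\mathfrak{gl}}_n)$ on every irreducible finite-dimensional module, for every regular twist and $q$ not a root of unity. The eigenvalues correspond bijectively to the solutions of a matrix form of the Bethe equations that lie on the characteristic variety of an intersection cohomology sheaf. Their multiplicities are given by the characteristic cycle. As consequences, the perfect integrability conjecture is false, and there are irreducible modules on which the spectrum is not simple for any twist.

## 1. Introduction

Chervov, Falqui, Rubtsov and Silantyev [CFRS] obtain the higher transfer matrices of the XXZ chain from the characteristic polynomial of a $q$-Manin matrix. Their stated reason for considering them is that the first transfer matrix alone does not ensure a simple joint spectrum. This leads to the completeness problem: on a given irreducible module, which joint eigenvalues occur, and with what multiplicities?

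**Previous results.**

- For tensor products of vector representations, Mukhin, Tarasov and Varchenko [MTV] identify the spectrum with a fibre of a discrete Wronski map. The trigonometric version is in [RTV].
- Ilin, Mashanova-Golikova and Rybnikov [IMR] prove cyclicity of the Bethe algebra on tame Yangian modules with generic evaluation parameters, and simplicity of the spectrum under reality conditions. For $\mathfrak{gl}_2$ see [Ma].
- For general modules, Frenkel and Hernandez [FH] express the eigenvalues through Baxter polynomials. This does not determine which polynomials occur in a given irreducible module, or how often.
- For Gaudin models the Bethe algebra always acts cyclically [FFR, Ry]. Lu [Lu, Conjecture 1.2] conjectured that, for the XXX chain with regular twist, every irreducible finite-dimensional module is *perfectly integrable*: the Bethe algebra acts cyclically and its image is a Frobenius algebra. He expected the same for XXZ.

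**New results.** All of them hold for both the XXX and the XXZ chain.

- Theorem 1 gives the spectrum and its multiplicities on every irreducible module, with no genericity assumption on the Drinfeld polynomials.
- Theorem 2 gives geometric criteria for simple spectrum and for perfect integrability on a family of zero weight spaces.
- Theorem 3 disproves Lu's conjecture with an explicit module for $\mathfrak{gl}_{10}$.
- Theorem 4 shows that multiplicities on irreducible modules can be exponentially large in $n$ for all twists at once.

We do not treat other Lie types or roots of unity.

**Sources of ideas.** Our Wronskian arguments are a form of bispectral duality, which goes back to Wilson [Wi]. The Steinberg variety was suggested by its role in the local geometric Langlands correspondence [FG]. Non-Gorenstein points cause a similar jump of eigenspaces for $p$-adic eigenforms [HHS]. Section 7 uses torus localization in the spirit of [EM], and was suggested by the multiplicativity of the dual semicanonical basis [GLS].

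## 2. Statements

### 2.1. The models

Fix $n\ge2$. We treat two cases together.

- **(R)** The Yangian: $q=1$, $u^{[j]}=u+j$, and $\eta_z(u)=1/(u-z)$.
- **(T)** The quantum loop algebra: $q\in\mathbb C^\times$ is not a root of unity, $u^{[j]}=q^{2j}u$, and $\eta_z(u)=(q-q^{-1})z/(u-z)$. Evaluation parameters $z$ are nonzero.

We use the notation $u^{[j]}$ for matrices too. The *orbit* of $z$ is $\{z^{[j]}:j\in\mathbb Z\}$.

On the vector representation $V_1(z)=\mathbb C^n$, with matrix units $e_{ij}$, the Lax matrix is
$$\mathsf L_{ij}(u)=\delta_{ij}q^{e_{ii}}+\big((q-q^{-1})\mathbf 1_{i<j}+\eta_z(u)\big)e_{ji}.$$
In case (T) this is the $R$-matrix of [CFRS, §6]. Lax matrices multiply under tensor products.

For a twist $c\in(\mathbb C^\times)^n$, the commuting transfer matrices are $T_0=1$ and
$$T_k(u)=\sum_{i_1<\dots<i_k}c_{i_1}\cdots c_{i_k}\sum_{\pi\in S_k}(-q)^{-\operatorname{inv}\pi}\,\mathsf L_{i_{\pi(1)}i_1}(u^{[1-k]})\cdots\mathsf L_{i_{\pi(k)}i_k}(u).\tag{1}$$
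Their Taylor coefficients at $u=\infty$ generate the *Bethe algebra*, which preserves weight spaces. We call $c$ *regular* if $c_i/c_j\notin q^{\mathbb Z}$ for $i\ne j$. An *eigenvalue* always means a joint eigenvalue, and its *multiplicity* is the dimension of the generalized joint eigenspace.

For $0\le m\le n$, let $V_m(z)$ be the $m$-th exterior power evaluation module. Put $V_m(z)=0$ for other $m$. We use the following standard facts.

- $V_m(z)$ is a subquotient of $V_1(z)\otimes V_1(z^{[1]})\otimes\dots\otimes V_1(z^{[m-1]})$.
- Its Lax matrix has at most a simple pole at $z$, and no other pole.
- It has a weight basis indexed by the $m$-subsets $J\subset\{1,\dots,n\}$. The leading principal minor (the inner sum in (1) for $\{1,\dots,k\}$) acts on the vector $J$ by
$$q^{r}\,\frac{u-z^{[-1]}}{u-z^{[r-1]}},\qquad r=|J\cap\{1,\dots,k\}|.\tag{2}$$

### 2.2. Irreducible modules

Divide $\{1,\dots,N\}$ into intervals, called *blocks*. Choose parameters $\kappa_1,\dots,\kappa_N$ that are constant on blocks and lie in different orbits for different blocks. Choose integers $a_i,b_i$ such that $a$ weakly increases and $b$ weakly decreases on each block. Put $d=\sum_i(b_i-a_i)$.

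Let $\mathcal W\subset S_N$ be the group of permutations preserving each block. For $y\in\mathcal W$ and $\varepsilon\in\mathbb C^N$ put
$$M_y(\varepsilon)=\bigotimes_{i=1}^N V_{\,n+a_i-b_{y(i)}}\big((\kappa_i+\varepsilon_i)^{[b_{y(i)}+1]}\big),\qquad M_y=M_y(0).$$

Suppose $M_w\ne0$ and $w$ is the shortest element of its double coset for the stabilizers of $a$ and $b$. Let $L_w$ be the composition factor of $M_w$ containing the highest weight. Every irreducible finite-dimensional module is some $L_w$, up to tensoring with a one-dimensional module. That operation only rescales the transfer matrices and the twist.

The Kazhdan–Lusztig formula for these modules ([Ar] in case (R), [CDFL, §5] in case (T)) is
$$[L_w]=\sum_{y\le w}(-1)^{\ell(w)-\ell(y)}P_{y,w}(1)\,[M_y].\tag{3}$$

All weights $\lambda$ of these modules satisfy $0\le\lambda_i\le N$ and $\sum\lambda_i=nN-d$. We consider only such $\lambda$, and put $\gamma_i=c_iq^{-\lambda_i}$.

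### 2.3. The Steinberg variety

Let $\kappa=\operatorname{diag}(\kappa_i)$, and let $G\subset GL_N$ be its centralizer. A *flag* $F$ consists of a complete flag in each block of $\mathbb C^N$, with members $F_i$ indexed by the elements of that block. Let $O_y$ be the $G$-orbit of the pair
$$F_k=\langle e_i:i\le k\rangle,\qquad F'_k=\langle e_i:y(i)\le k\rangle,$$
where $i$ runs over the block of $k$.

Let $X$ be the scheme of triples $(F,F',E)$ with $E\in\operatorname{Lie}G$ preserving both flags. Let $\mathrm{St}\subset X$ be the subscheme where $E$ strictly lowers both flags. Its irreducible components $\Lambda_y$ are the closures of the conormal bundles of the $O_y$.

Let $\mathrm{IC}_w$ be the intersection cohomology sheaf of $\overline{O}_w$, and write its characteristic cycle as
$$CC(\mathrm{IC}_w)=\sum_{y\le w}m_{y,w}[\Lambda_y].$$
The integers $m_{y,w}\ge0$ are the microlocal multiplicities of Schubert varieties. The support of this cycle is the characteristic variety $SS(\mathrm{IC}_w)$.

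Let $X_y\subset X$ be the reduced closure of the part lying over $O_y$. Let $\varepsilon:X\to\mathbb C^N$ record the eigenvalues of $E$ along $F$. We use the following results of Bezrukavnikov and Riche [BR, Theorem 2.2.1 and Proposition 2.13.7 of the arXiv version]; see also [BHS, §2].

> **(BR)** The variety $X_y$ is Cohen–Macaulay of dimension $\dim G$. The scheme $X_y\cap\varepsilon^{-1}(0)$ lies in $\mathrm{St}$. Its fundamental cycle $\sum_{v\le y}r_{v,y}[\Lambda_v]$ is the characteristic cycle of the standard perverse sheaf on $O_y$. In particular $r_{y,y}=1$.

Expanding $\mathrm{IC}_w$ in standard sheaves gives
$$m_{v,w}=\sum_y(-1)^{\ell(w)-\ell(y)}P_{y,w}(1)\,r_{v,y}.\tag{4}$$

### 2.4. The main theorems

Put $F_{\le j}=\sum_{a_i\le j}F_i$ and $F'_{\ge j}=\sum_{b_i\ge j}F'_i$. Let $Y$ be the scheme of quadruples $(F,F',E,g)$, where $(F,F',E)\in X$ and $g=\sum_jg_jx^j\in\mathbb C^N[x^{\pm1}]$ satisfies two conditions:

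- $g_j\in F_{\le j}\cap F'_{\ge j}$ for all $j$;
- the vectors $g_j$ generate $\mathbb C^N$ under $\kappa$ and $E$.

Put $K=\kappa+E$ and $Q=Y/G$. Let $Q^y\subset Q$ be the part lying over $\Lambda_y$. Let $\mathbf P=\prod_{i=1}^n\mathbb P^{\lambda_i}$ parametrize tuples of nonzero polynomials $p_i(u)$ with $\deg p_i\le\lambda_i$, each up to a scalar.

**Definition.** A *Bethe datum* of weight $\lambda$ is a point $\beta=(F,F',E,g,p)$ of $Q\times\mathbf P$ such that $(F,F',E)\in\mathrm{St}$ and
$$\sum_j\gamma_i^{\,j}\,p_i\big(K^{[j]}\big)\,g_j=0\qquad(i=1,\dots,n).\tag{5}$$

We will see that $Q^y\times\mathbf P$ is empty or of dimension $nN$, which is the number of scalar equations in (5). Let $i_y(\beta)$ be the intersection multiplicity (Hilbert–Samuel multiplicity) of these equations on $Q^y\times\mathbf P$ at $\beta$. It is positive if $(F,F',E)\in\Lambda_y$ and zero otherwise.

**Theorem 1.** *Let $c$ be regular.*

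*(a) There are finitely many Bethe data of weight $\lambda$, and each has $\deg p_i=\lambda_i$. For each datum $\beta$, the Baxter equations*
$$\sum_{k=0}^n(-\gamma_i)^{-k}\,T_k(u)\,p_i(u^{[-k]})=0\qquad(i=1,\dots,n),\qquad T_0=1,\tag{6}$$
*have a unique solution $T^\beta=(T_1,\dots,T_n)$ in scalar rational functions. The map $\beta\mapsto T^\beta$ is injective.*

*(b) Every eigenvalue on $(L_w)_\lambda$ has the form $T^\beta$, and*
$$\operatorname{mult}\big(T^\beta,(L_w)_\lambda\big)=\sum_{y\le w}m_{y,w}\;i_y(\beta).$$
*In particular, the eigenvalues on $(L_w)_\lambda$ correspond bijectively to the Bethe data with $(F,F',E)\in SS(\mathrm{IC}_w)$.*

For example, if $w$ is the longest element, which is the case of tame modules, the last condition is $E=0$. If $w$ is the identity, it is $F=F'$.

Call $(a,b)$ *strict* if $a$ and $b$ are strictly monotone on each block.

**Theorem 2.** *Suppose $d=n$, and let $\lambda=(N-1,\dots,N-1)$, the zero weight for $\mathfrak{sl}_n$.*

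*(a) For generic regular $c$, every Bethe datum lies over exactly one $\Lambda_y$, and its multiplicity on $(L_w)_\lambda$ is $m_{y,w}$. If $(a,b)$ is strict, the generic spectrum on $(L_w)_\lambda$ is simple if and only if $m_{y,w}\le1$ for all $y$ with $M_y\ne0$.*

*(b) Suppose $CC(\mathrm{IC}_w)=[\Lambda_w]$, and let $c$ be any regular twist. Consider the points of $\Lambda_w$ that underlie Bethe data. If $\Lambda_w$ is smooth at all of them, then $(L_w)_\lambda$ is perfectly integrable. If $(L_w)_\lambda$ is perfectly integrable, then $\Lambda_w$ is Gorenstein at all of them.*

**Theorem 3.** *Let $n=10$, and let $L$ be the irreducible module with the same highest weight as*
$$V_8(z)\otimes V_9(z^{[1]})\otimes V_9(z^{[2]})\otimes V_6(z^{[3]})\otimes V_8(z^{[4]}).$$
*Let $c_1,\dots,c_{10}$ be the tenth roots of unity. This twist is regular, and $L$ is not perfectly integrable.*

**Theorem 4.** *Let $j\ge1$ and $n\ge32j$. There is an irreducible finite-dimensional module with a weight space on which, for every $c\in(\mathbb C^\times)^n$, some eigenvalue has multiplicity at least $\binom{j}{\lfloor j/2\rfloor}$.*

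## 3. Baxter polynomials

Throughout, $R$ denotes an Artinian local $\mathbb C$-algebra with residue field $\mathbb C$. Let $\sigma_k$ be the $k$-th elementary symmetric function. In this section $c$ is regular.

**The degree rule.** Suppose $T_k\in R[[u^{-1}]]$ and $T_k(\infty)=\sigma_k(c_1q^{\lambda_1},\dots,c_nq^{\lambda_n})$. Substitute a polynomial with leading term $\alpha u^r$ for $p_i$ in (6).

- In case (T), the coefficient of $u^r$ is $\alpha\prod_j\big(1-c_jq^{\lambda_j}/\gamma_iq^{2r}\big)$.
- In case (R), the coefficient of $u^{r-1}$ is $\alpha(r-\theta_i)\prod_{j\ne i}(1-c_j/c_i)$. Here $\theta_i$ depends only on $c$ and the coefficients of $u^{-1}$ in the $T_k$.

So a nonzero polynomial solution has degree $\lambda_i$, provided that $\theta_i=\lambda_i$ in case (R).

These hypotheses hold for an eigenvalue of weight $\lambda$. Indeed, $\mathsf L(\infty)$ is triangular, and in case (R) the coefficient of $u^{-1}$ in $T_k$ is $\sum_j\lambda_jc_j\,\partial\sigma_k/\partial c_j$.

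Conversely, let $p_i\in R[u]$ be monic of degree $\lambda_i$. View (6) as a linear system for $T_1,\dots,T_n$. The leading coefficient of its determinant is, up to a nonzero factor, the Vandermonde determinant of the distinct numbers $(c_iq^{\lambda_i})^{-1}$. So there is a unique solution $T$. It satisfies the hypotheses above, because the $p_i$ solve (6). Applying the degree rule to the difference of two monic solutions shows that **$T$ determines $p$**.

The next lemma is known in case (R) [MTV]; compare [FH, RTV] in case (T). We give a uniform proof. Its mechanism is that of the oscillator construction of $Q$-operators [BFLMS].

**Lemma 5.** *Let $T$ be an eigenvalue of weight $\lambda$ on a subquotient of $V_1(z_1)\otimes\dots\otimes V_1(z_l)$. Then for each $i$, equation (6) has a polynomial solution $p_i$ of degree $\lambda_i$.*

*Proof.* Take variables $\xi_i$ commuting with the Lax matrix and satisfying $\xi_j\xi_i=q\xi_i\xi_j$ for $i<j$. Put $\ell_i(u)=\sum_j\mathsf L_{ij}(u)\xi_j$. For an ordered monomial $\xi^\nu=\xi_{i_1}\cdots\xi_{i_k}$, define
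$$\ell_{i_1}(u)\,\ell_{i_2}(u^{[1]})\cdots\ell_{i_k}(u^{[k-1]})=\sum_{\nu'}\mathsf L_{\nu\nu'}(u)\,\xi^{\nu'},\qquad s_k(u)=\sum_{|\nu|=k}c^\nu\,\mathsf L_{\nu\nu}(u).\tag{7}$$

Let $\tau f(u)=f(u^{[1]})$. The matrix $(c_i\mathsf L_{ij}(u)\tau)$ is a $q$-Manin matrix ([CFRS, §6.1], and [CF] for $q=1$). This has two consequences.

First, the $\ell_i(u)\tau$ satisfy the same relations as the $\xi_i$. Hence the matrices $(\mathsf L_{\nu\nu'})$ multiply under tensor products.

Second, the quantum MacMahon master theorem [GLZ] says that the series $\sum_ks_k(u)\tau^k$ and $\sum_k(-1)^kT_k(u^{[k-1]})\tau^k$ are mutually inverse. Thus
$$\sum_{j=0}^n(-1)^j\,s_{k-j}(u)\,T_j(u^{[k-1]})=0\qquad(k\ge n).\tag{8}$$

We now compute (7) on $V_1(z)$, in the basis $|1\rangle,\dots,|n\rangle$. Put $|\xi\rangle=\sum_j\xi_j|j\rangle$ and $\eta=\eta_z$. Direct calculation gives
$$\ell_i(u)=\ell_i(\infty)+\eta(u)|\xi\rangle\langle i|,\qquad \ell_i(u)|\xi\rangle=(q+\eta(u))\,|\xi\rangle\xi_i,$$
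$$(q+\eta(u))\,\eta(u^{[1]})=q^{-1}\eta(u).$$
Expand the product (7) according to the last factor in which the summand $\eta\,|\xi\rangle\langle i|$ is chosen. The scalar factors telescope, so $\mathsf L_{\nu\nu'}(u)=A+\eta(u)A'$ with $A,A'$ independent of $u$.

The entry $\langle r|\mathsf L_{\nu\nu'}(u)|s\rangle$ vanishes unless $\nu'=\nu-\mathbf 1_s+\mathbf 1_r$. In case (R) it then equals $\delta_{rs}+\nu_s\eta(u)$.

In case (T) the entry is determined by its values at $\infty$ and $0$, where
$$\ell_i(\infty)=q^{e_{ii}}\xi_i+(q-q^{-1})\sum_{r>i}e_{ri}\xi_r,\qquad \ell_i(0)=q^{-e_{ii}}\xi_i-(q-q^{-1})\sum_{r<i}e_{ri}\xi_r.$$
Multiply the former in increasing order and the latter in decreasing order. Then at most one off-diagonal term acts. For $r=s$ the two values are $q^{\pm\nu_s}$. For $r\ne s$ one value is zero. The other is a geometric sum, equal to $\pm(q^{\nu_s}-q^{-\nu_s})$ times $q$ raised to an integral affine function of $\nu$.

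In both cases $(u-z)$ times the entry has degree at most one in $u$. It is a polynomial in $\nu$ in case (R), and a Laurent polynomial in the $q^{\nu_j}$ in case (T). It vanishes when $\nu'$ would have a negative entry.

Put $P(u)=\prod_t(u-z_t)$. It follows that on the tensor product, $P(u)\mathsf L_{\nu\nu}(u)$ is polynomial in $u$ and has the same kind of dependence on $\nu\in\mathbb N^n$. Sum over $|\nu|=k$ and take partial fractions of the generating function in $k$. This gives
$$P(u)s_k(u)=\sum_{i=1}^nc_i^k\,S_i(u,k),$$
where $S_i$ is polynomial in $u$, and is polynomial in $k$ in case (R) and Laurent polynomial in $q^k$ in case (T). The identity passes to subquotients.

Let $v$ be an eigenvector for $T$. By the MacMahon identity at $u=\infty$, the operator $s_k(\infty)$ acts on $v$ by the complete symmetric function $h_k(c_1q^{\lambda_1},\dots,c_nq^{\lambda_n})$. Each exponential $(c_iq^{\lambda_i})^k=\gamma_i^kq^{2k\lambda_i}$ occurs in it with nonzero coefficient.

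Hence, for generic $u_0$, the sequence $k\mapsto s_k(u_0)v$ has a nonzero component of the form $\gamma_i^k\,p(u_0^{[k-1]})$. Here $p$ is a vector-valued polynomial in case (R) and a Laurent polynomial in case (T).

Apply (8) to $v$. The resulting recurrence has scalar coefficients that are rational in $u_0^{[k-1]}$, so this component satisfies it separately. Therefore a nonzero coordinate of $p$ solves (6).

In case (T) we have $T_k(0)=\sigma_k(\gamma)$, and comparing lowest terms shows that the lowest power of $u$ in this solution is $u^0$. So in both cases the solution is a polynomial. Its degree is $\lambda_i$ by the degree rule. ∎

## 4. The geometry of Bethe data

### 4.1. The space $Q$

The group $G$ acts freely on $Y$. A pair $(E,g)$ modulo $G$ amounts to choosing, for each block, a quotient of a fixed free $\mathbb C[t]$-module. The module has one generator for each relevant $j$, the length of the quotient is the size of the block, and $t$ acts as $E$.

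Thus $Q$ is a closed subscheme of a double flag bundle over a product of Quot schemes of $\mathbb A^1$, and $Y\to Q$ is a principal bundle. Quot schemes are projective over symmetric powers. Hence **$\varepsilon:Q\to\mathbb C^N$ is projective**.

The subspace $F_{\le j}+F'_{\ge j}$ is stable under $\kappa$ and $E$ and contains every $g_k$. So on $Y$ it equals $\mathbb C^N$. On the open subset of $X$ where this holds for all $j$, the intersections $F_{\le j}\cap F'_{\ge j}$ form vector bundles. Their total rank is
$$\sum_j\big(\#\{i:a_i\le j\}-\#\{i:b_i<j\}\big)=d+N.$$
The scheme $Y$ is open in their direct sum. Hence **$Y\to X$ is smooth of relative dimension $d+N$**.

Let $Q_y\subset Q$ be the part lying over $X_y$. If nonempty, $Q_y$ is Cohen–Macaulay of dimension $d+N$ by (BR), and $Q^y$ is a projective variety of dimension $d$. The fibre of $Q_y$ at $\varepsilon=0$ has fundamental cycle $\sum_vr_{v,y}[Q^v]$.

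### 4.2. The Wronskian

Define $\Theta(hx^j)=K^{[j]}h\,x^j$ for vectors $h$. Thus $\Theta=x\partial_x+K$ in case (R), and $(\Theta g)(x)=Kg(q^2x)$ in case (T). Equation (5) reads $(p_i(\Theta)g)(\gamma_i)=0$. Put
$$W(x)=\det(g,\Theta g,\dots,\Theta^{N-1}g).$$

**Lemma 6.** *Consider an $R$-point of $Y$ lying over $\mathrm{St}$.*

*(i) $W$ is nonzero modulo the maximal ideal of $R$, and its exponents lie between $\sum a_i$ and $\sum b_i$. The coefficient of $x^{\sum b_i}$ is $\det(v,Bv,\dots,B^{N-1}v)$. Here $v=(\bar g_j)_j\in\bigoplus_jF'_{\ge j}/F'_{\ge j+1}$, and $B$ acts on the $j$-th summand by $K^{[j]}$. The analogous formula with $F$ gives the coefficient of $x^{\sum a_i}$.*

*(ii) If $p$ is monic of degree $r\le N$ and $(p(\Theta)g)(\gamma)=0$ with $\gamma\in\mathbb C^\times$, then $W$ is divisible by $\prod_{s=0}^{N-r-1}(x-q^{-2s}\gamma)$. This holds for arbitrary $K$ and $g$.*

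*(iii) Suppose the two extreme coefficients in (i) are units. Let $\mathcal D=\Theta^N+\sum_{r<N}d_r(x)\Theta^r$, with $d_r\in R((x^{-1}))$, be the unique such operator annihilating $g$. Then $d_0,\dots,d_{N-1}$ determine the corresponding $R$-point of $Q$.*

*Proof.* (i) Suppose $R=\mathbb C$ and $W=0$. Then the vectors $\Theta^rg$, $r\ge0$, span a proper subspace of $\mathbb C(x)^N$. The matrices $K^{[j]}$ have pairwise disjoint spectra. Applying polynomials in $\Theta$ to $g$ therefore produces every vector $K^rg_jx^j$. These vectors span $\mathbb C(x)^N$, a contradiction.

In a basis adapted to $F'$, the $i$-th coordinate of $\Theta^rg$ has degree at most $b_i$. Its coefficient of $x^{b_i}$ is the $i$-th coordinate of $B^rv$. This proves the claims about the top term. The bottom term is treated in the same way.

(ii) Write $p(\Theta)g=(x-\gamma)h$. By column operations, replace the last $N-r$ columns of $W$ with $\Theta^s((x-\gamma)h)$ for $0\le s<N-r$. Each of these equals $(q^{2s}x-\gamma)\Theta^sh$ plus a combination of the $\Theta^{s'}h$ with $s'<s$. Taking determinants proves the claim.

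(iii) Let $(E,g)$ and $(\tilde E,\tilde g)$ have the same coefficients $d_r$. Define $H=\sum_jH_jx^j\in GL_N(R((x^{-1})))$ by $H\Theta^rg=\tilde\Theta^r\tilde g$ for $0\le r<N$. In these two bases the operators have the same companion form, so $H\Theta=\tilde\Theta H$.

Applying this identity to constant vectors gives $H_jK=\tilde K^{[j]}H_j$. Modulo the maximal ideal, the spectra of $K$ and $\tilde K^{[j]}$ are disjoint for $j\ne0$. So $H_j=0$ for $j\ne0$, and for the same reason $H_0$ is block diagonal. Thus $H\in G(R)$ carries $(E,g)$ to $(\tilde E,\tilde g)$.

It remains to recover the flags from $(E,g)$. By (i), $v$ is cyclic for $B$. Hence $F'_{\ge j}$ is the $R[K]$-span of the $g_k$ with $k\ge j$, and each block of $F'_{\ge j}/F'_{\ge j+1}$ is cyclic for $E$. On a cyclic module, the only complete flag strictly lowered by $E$ is the flag of images of the powers of $E$. So $F'$ is determined, and similarly so is $F$. ∎

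**Proposition 7.** *Let $c$ be regular. In an $R$-valued Bethe datum, each $p_i$ can be normalized to be monic of degree $\lambda_i$. The datum is determined by the solution $T$ of (6).*

*Proof.* First take $R=\mathbb C$. The divisors of $W$ that Lemma 6(ii) gives for different $i$ are coprime. Their degrees add up to
$$\sum_i(N-\deg p_i)\ \ge\ \sum_i(N-\lambda_i)=d.$$
By Lemma 6(i) equality must hold, so $\deg p_i=\lambda_i$.

For general $R$ we may therefore take the $p_i$ monic, and the same argument gives
$$W=\omega\,x^{\sum a_i}\prod_{i=1}^n\ \prod_{s=0}^{N-\lambda_i-1}(x-q^{-2s}\gamma_i),\qquad\omega\in R^\times .$$
So Lemma 6(iii) applies. Since $T$ determines $p$ by Section 3, it suffices to show that $T$ determines $\mathcal D$.

For generic $u\in\mathbb C$, put $f_u(x)=\sum_k(-1)^kT_k(u)x^{-k}$ and $\Theta_u(x^j)=u^{[j]}x^j$. By (6), the pair $(K\oplus u,\ g\oplus f_u)$ of size $N+1$ again satisfies (5). Let $W^+$ be its Wronskian. It has three properties.

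- Its exponents lie between $\sum a_i-n$ and $\sum b_i$.
- By Lemma 6(ii), it is divisible by $\prod_i\prod_{s=0}^{N-\lambda_i}(x-q^{-2s}\gamma_i)$.
- Its top coefficient is $\omega\det(u-B)=\omega\prod_l(u-\kappa_l^{[b_l]})$. This follows from the calculation in Lemma 6(i) and the Cayley–Hamilton theorem.

These properties determine $W^+$. A column operation now gives
$$\Big(\Theta_u^N+\sum_{r<N}d_r(x)\Theta_u^r\Big)f_u=\frac{W^+}{W}=\prod_{l=1}^N\big(u-\kappa_l^{[b_l]}\big)\prod_{i=1}^n\big(1-q^{-2(N-\lambda_i)}\gamma_i/x\big).$$
Take $N$ distinct generic values of $u$. The matrix $(\Theta_u^rf_u)_{u,r}$ is invertible over $R[[x^{-1}]]$, because its constant term is a Vandermonde matrix. So these equations determine the $d_r$ from $T$. ∎

**Proof of Theorem 1(a).** The scheme of Bethe data is projective. By Proposition 7 it maps injectively to the affine space of tuples of monic polynomials, so it is finite. The other assertions follow from Proposition 7 and Section 3. ∎

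## 5. Proof of Theorem 1(b)

We prove that for every $y\in\mathcal W$, all eigenvalues on $(M_y)_\lambda$ have the form $T^\beta$, and
$$\operatorname{mult}\big(T^\beta,(M_y)_\lambda\big)=\sum_vr_{v,y}\;i_v(\beta).\tag{9}$$
Multiplicities are additive in exact sequences, so (3), (4) and (9) give the theorem.

**Step 1: a flat family.** Let the twist $c'$ vary, and let
$$\mathcal Z\subset Q_y\times\mathbf P\times(\mathbb C^\times)^n$$
be the subscheme defined by (5). It is projective over the space $S=\mathbb C^N\times(\mathbb C^\times)^n$ of pairs $(\varepsilon,c')$.

The fibre over $(0,c)$ is finite by part (a). Shrink $S$ to a Zariski neighbourhood of $(0,c)$. Then $\mathcal Z\to S$ is finite, $\deg p_i=\lambda_i$ on $\mathcal Z$, and the Taylor coefficients of the solution $T$ of (6) are regular functions on $\mathcal Z$.

Locally, $\mathcal Z$ is cut out by $nN$ equations in a Cohen–Macaulay variety of dimension $nN+\dim S$. Being finite over $S$, it is empty or Cohen–Macaulay of pure dimension $\dim S$. Since $S$ is smooth, $\mathcal Z$ is flat over $S$.

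**Step 2: the degree of the family.** Let $(\varepsilon,c')$ be very general, and put $z_i=\kappa_i+\varepsilon_i$. The fibre of $X_y$ over $\varepsilon$ is the $G$-orbit of the standard pair of flags in $O_y$ together with $E=\operatorname{diag}(\varepsilon_i)$. The stabilizer is the diagonal torus.

A point of $Q_y$ over $\varepsilon$ is therefore an $N$-tuple of nonzero Laurent polynomials
$$g^{(i)}=\sum_{j=a_i}^{b_{y(i)}}g_{ij}x^j,$$
each up to a scalar. Equations (5) become
$$\sum_j\gamma_k^{\,j}\,p_k(z_i^{[j]})\,g_{ij}=0\qquad(1\le i\le N,\ 1\le k\le n),\tag{10}$$
with $\gamma$ computed from $c'$. These are bilinear equations on $\prod_i\mathbb P^{\,b_{y(i)}-a_i}\times\prod_k\mathbb P^{\lambda_k}$.

By Bézout's theorem, the length of the fibre of $\mathcal Z$ is the coefficient of $\prod_is_i^{\,b_{y(i)}-a_i}\prod_kt_k^{\lambda_k}$ in $\prod_{i,k}(s_i+t_k)$. This is the number of $0/1$ matrices with row sums $n+a_i-b_{y(i)}$ and column sums $\lambda_k$. It equals $\dim(M_y)_\lambda$, including when $M_y=0$.

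**Step 3: the general fibre is the spectrum.** We may assume $M_y\ne0$. The leading principal minors act triangularly on $M_y(\varepsilon)$, with diagonal entries equal to products of the functions (2). Since the $z_i$ lie in distinct orbits, these entries distinguish the basis vectors.

As all ratios $c'_{k+1}/c'_k$ tend to $0$, the operator $T_k/(c'_1\cdots c'_k)$ tends to the $k$-th leading minor. So for general $c'$ there are $\dim(M_y)_\lambda$ distinct eigenvalues on $M_y(\varepsilon)_\lambda$.

Let $T$ be one of them, and take $p$ from Lemma 5. Fix $i$, and write the $i$-th tensor factor as $V_m(\zeta)$. Put $u_0=\zeta^{[m-1]}=z_i^{[a_i+n]}$.

By (1), the poles of $T_k$ in the orbit of $\zeta$ are simple and lie among $\zeta,\dots,\zeta^{[k-1]}$. Suppose $m\ge1$. Then $T_k$ is regular at $u_0$ for $k<m$, while $T_n$ has a pole there by (2). Put
$$g_{i,\,a_i+n-k}=(-1)^k\operatorname{Res}_{u=u_0}T_k(u)\qquad(m\le k\le n).$$
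If $m=0$, use the values $T_k(u_0)$ in place of the residues.

In both cases $g^{(i)}$ is nonzero and has exponents in $[a_i,b_{y(i)}]$. Taking the residue or value of (6) at $u_0$ gives (10). So $T$ comes from a point of the fibre of $\mathcal Z$.

Distinct eigenvalues give distinct points, because $p$ determines $T$. By Step 2, the fibre is reduced and its points correspond bijectively to the eigenvalues.

**Step 4: specialization.** Let $\varphi$ be a polynomial in the Taylor coefficients of the $T_k$. Its trace on $M_y(\varepsilon)_\lambda$ is a regular function on $S$. So is its trace on the locally free $\mathcal O_S$-module $\mathcal O_{\mathcal Z}$. The two functions agree on a dense set by Step 3, hence also at $(0,c)$.

As $\varphi$ is arbitrary, every eigenvalue on $(M_y)_\lambda$ is some $T^\beta$. Its multiplicity is the length at $\beta$ of the fibre $\mathcal Z_{(0,c)}$.

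This fibre is cut out by a system of parameters in the Cohen–Macaulay scheme $(Q_y\cap\varepsilon^{-1}(0))\times\mathbf P$. Its length therefore equals the Hilbert–Samuel multiplicity of those parameters. The ambient scheme has fundamental cycle $\sum_vr_{v,y}[Q^v\times\mathbf P]$, so the associativity formula for multiplicities gives (9). ∎

## 6. Zero weight spaces and perfect integrability

### Proof of Theorem 2

Since $d=n$, Lemma 6(i) gives a morphism between spaces of dimension $n$:
$$\mathrm{Wr}:Q^y\to\mathbb P^n,\qquad(F,F',E,g)\mapsto[x^{-\sum a_i}W].$$

Since $\lambda_i=N-1$, equation (5) for $p_i$ is a linear relation among the $N$ columns of $W$ at $x=\gamma_i$. At a Bethe datum the first $N-1$ columns are independent there, by Proposition 7. So locally (5) expresses $p_i$ as a regular function on $Q$ and imposes the single condition $W(\gamma_i)=0$.

Thus the scheme of Bethe data on $Q^y$ is the fibre of $\mathrm{Wr}$ over $\prod_i(x-\gamma_i)$.

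**(a)** The intersections $Q^y\cap Q^v$ for $y\ne v$, and the singular loci of the $Q^y$, have dimension less than $n$. A generic fibre avoids them, and it is reduced by generic smoothness. So each datum lies over exactly one $\Lambda_y$ and has $i_y(\beta)=1$. Theorem 1 now gives the first assertion.

Suppose $(a,b)$ is strict. If $M_y=0$, then (9) shows that there are no data over $\Lambda_y$.

If $M_y\ne0$, take the standard pair of flags in $O_y$, with $E=0$ and $g^{(i)}=x^{a_i}+x^{b_{y(i)}}$. Both extreme coefficients of $W$ are nonzero multiples of nonzero Vandermonde determinants. The fibre of $\mathrm{Wr}$ through this point is projective. By Lemma 6(iii), its points are separated by regular functions, namely the coefficients of the $d_r$. So this fibre is finite, and $\mathrm{Wr}$ is surjective. Hence data over $\Lambda_y$ exist for every regular twist, which proves the criterion.

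**(b)** Let $U$ be a small affine neighbourhood of $c$, and put $\mathcal L=(L_w)_\lambda\otimes\mathcal O(U)$. Let $\mathcal B\subset\operatorname{End}\mathcal L$ be the $\mathcal O(U)$-algebra generated by the coefficients of the transfer matrices. It is finite and torsion-free over $\mathcal O(U)$. Its generic fibre is reduced by (a), so $\mathcal B$ is reduced.

The map $U\to\mathbb P^n$ sending a twist to $\prod_i(x-\gamma_i)$ is étale. Hence $\Sigma=Q^w\times_{\mathbb P^n}U$ is étale over $Q^w$. In particular it is reduced and of pure dimension $n$, or empty. After shrinking $U$, it is finite over $U$.

By Proposition 7, finitely many Taylor coefficients of $T$ define a monomorphism from the fibre $\Sigma_c$ to an affine space $\mathbb A$. This is a closed embedding, since $\Sigma_c$ is finite. Include enough coefficients to generate $\mathcal B$ as well. By Nakayama's lemma, after shrinking $U$, both $\Sigma$ and $\operatorname{Spec}\mathcal B$ are closed subschemes of $\mathbb A\times U$.

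Both are reduced, and all their components dominate $U$. By Theorem 1 they have the same points over the Zariski dense set of regular twists. Therefore
$$\operatorname{Spec}\mathcal B=\Sigma .$$
By Section 4.1, $\Sigma$ is smooth, or Gorenstein, at a point exactly when $\Lambda_w$ is so at the underlying point.

Suppose $\Sigma$ is smooth along $\Sigma_c$. The module $\mathcal L$ is free over $\mathcal O(U)$, so it is maximal Cohen–Macaulay over $\mathcal B$. Hence it is locally free near $\Sigma_c$, and its rank is one by (a). Thus $(L_w)_\lambda$ is the regular representation of the complete intersection $\mathcal O(\Sigma_c)$, and it is perfectly integrable.

Conversely, suppose $(L_w)_\lambda$ is perfectly integrable at $c$. By Nakayama's lemma $\mathcal L$ is cyclic near $c$. It is also faithful, so $\mathcal L\cong\mathcal B$. Thus $\mathcal B$ is flat over the smooth variety $U$, and its fibre at $c$ is a Frobenius algebra. So $\Sigma$ is Gorenstein along $\Sigma_c$. ∎

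### Proof of Theorem 3

Take one block with $N=5$ and $\kappa^{[3]}=z$, and put
$$a=(0,1,2,3,4),\qquad b=(6,5,4,3,2),\qquad w=52431 .$$
Then $L=L_w$ and $d=10=n$.

Suppose $L$ is perfectly integrable. A commutative algebra that acts cyclically is its own commutant, so the image of the Bethe algebra contains the weight projections. Hence $L_\lambda$ is perfectly integrable for $\lambda=(4,\dots,4)$.

The variety $\overline O_w$ is $\{\dim(F_2\cap F'_2)\ge1\}$. It is pulled back from a product of Grassmannians. Schubert varieties in Grassmannians have irreducible characteristic cycles [BFL], so $CC(\mathrm{IC}_w)=[\Lambda_w]$. By Theorem 2(b), it suffices to find a Bethe datum over a non-Gorenstein point of $\Lambda_w$.

**The singularity.** Consider a point with $F_2=F'_2$ and $E=0$. Near it, up to a smooth factor, $\Lambda_w$ is the conormal variety of
$$\{A\in\operatorname{Hom}(\mathbb C^2,\mathbb C^3):\operatorname{rk}A\le1\}$$
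near the origin.

Identify $\mathbb C^2$ with its dual by a symplectic form. The conormal vectors at $A=\alpha\otimes v$ are then the tensors $\alpha\otimes\phi$ with $\phi\in(\mathbb C^3)^*$ and $\phi(v)=0$. So the conormal variety is
$$\{\alpha\otimes(v,\phi):\phi(v)=0\}\subset\mathbb C^2\otimes\mathbb C^6 .$$
This is the affine cone over the product of $\mathbb P^1$ and a smooth four-dimensional quadric, embedded by $\mathcal O(1,1)$. The canonical bundle of that product is $\mathcal O(-2,-4)$, which is not a power of $\mathcal O(1,1)$. So the cone is not Gorenstein at its vertex.

**The Bethe datum.** Take the standard pair of flags in $O_y$ for $y=21543$, so that $F_2=F'_2$. Put $E=0$ and
$$g=(1+sx^5,\ \ x+tx^6,\ \ x^2,\ \ x^3,\ \ x^4).$$
This is a point of $Y$ over $\Lambda_w$. Let $\Delta_{kl}$ be the Vandermonde determinant of $\kappa^{[k]},\kappa^{[l]},\kappa^{[2]},\kappa^{[3]},\kappa^{[4]}$. Then
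$$W=x^{10}\big(\Delta_{01}+(s\Delta_{51}+t\Delta_{06})\,x^5+st\,\Delta_{56}\,x^{10}\big).$$
All four determinants are nonzero. Choose $t=-s\Delta_{51}/\Delta_{06}$ to remove the middle term. Then choose $s$ so that the bracket is proportional to $x^{10}-q^{-40}$.

Now $W$ vanishes at every $\gamma_i=q^{-4}c_i$. So we have a Bethe datum over a non-Gorenstein point of $\Lambda_w$, a contradiction. ∎

## 7. Large multiplicities for every twist

### 7.1. From characteristic cycles to eigenvalues

**Proposition 8.** *Suppose there is one block, $(a,b)$ is strict, and $M_y$ and $M_w$ are nonzero. Let $\lambda$ be the highest weight of $L_y$. For every twist, the eigenvalue on the highest weight vector of $L_y$ occurs on $(L_w)_\lambda$ with multiplicity at least $m_{y,w}$.*

*Proof.* Put $\rho_i(v)=n+a_i-b_{v(i)}$. Then $\lambda$ is the partition conjugate to $\rho(y)$. By the rearrangement inequality, $\sum_i\rho_i(v)^2$ strictly decreases as $v$ increases in the Bruhat order.

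Suppose $\lambda$ is a weight of $M_v$. Then there is a $0/1$ matrix with row sums $\rho(v)$ and column sums $\lambda$. So $\rho(v)$ is dominated by $\rho(y)$, which gives $\sum\rho_i(v)^2\le\sum\rho_i(y)^2$. Consequently $(M_v)_\lambda=0$ for all $v<y$.

Let $c$ be regular, and let $\beta$ be the datum of the eigenvalue on the line $(M_y)_\lambda$. Formula (9) for $M_v$ gives $i_v(\beta)=0$ for $v<y$. Formula (9) for $M_y$ then gives $i_y(\beta)=1$. Theorem 1 proves the claim for regular $c$.

The eigenvalue depends polynomially on $c$, so having multiplicity at least $m_{y,w}$ is a Zariski closed condition on $c$. Hence it holds for all $c$. ∎

Kashiwara and Saito [KS] found $y<w$ with $m_{y,w}\ne0$. So two non-isomorphic irreducible modules can share an eigenvalue for every twist. For Theorem 4 we need large values of $m_{y,w}$.

### 7.2. Microlocal multiplicities are unbounded

Representations of the equioriented quiver $A_5$ are classified by multisegments $\mathfrak n$. Let $O_{\mathfrak n}$ be the corresponding orbit in the space of representations. Let $I_{\mathfrak n}$ be the constructible function giving the total dimension of the stalks of $\mathrm{IC}(\overline O_{\mathfrak n})$. We use three known results.

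1. *Zelevinsky's multiplicity formula* (see [CG, Ch. 8]). In the Grothendieck ring of affine Hecke algebras of type $A$, let $\zeta(\mathfrak n)$ and $Z(\mathfrak n)$ be the standard and simple classes. Then $\zeta(\mathfrak n+\mathfrak n')=\zeta(\mathfrak n)\zeta(\mathfrak n')$ and $[\zeta(\mathfrak n'):Z(\mathfrak n)]=I_{\mathfrak n}(O_{\mathfrak n'})$. The stalks of each IC sheaf lie in degrees of one parity.

2. *Leclerc's example* [Le, §4.2]. For $\mathfrak m=[1,2]+[2,4]+[3,3]+[4,5]$, the square $Z(\mathfrak m)^2$ is a sum of two simple classes.

3. *The Zelevinsky embedding* [Ze, LM]. The space of representations with a given dimension vector, of total dimension $N$, is isomorphic to an open subset of a Schubert variety in a partial flag variety of $GL_N$. Orbit closures are its intersections with Schubert subvarieties.

**Proposition 9.** *The multiplicity of the conormal variety of $O_{k\mathfrak m}$ in $CC(\mathrm{IC}(\overline O_{\mathfrak n}))$ equals $[Z(\mathfrak m)^k:Z(\mathfrak n)]$.*

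For $k=2$ this derives the Kashiwara–Saito example from Leclerc's.

*Proof.* Let $f$ be a constructible function on a vector space. Expand $f$ in the local Euler obstructions of irreducible subvarieties, and let $\mu(f)$ be the coefficient of the subvariety $\{0\}$. Up to sign, $\mu(f)$ is the multiplicity of the cotangent fibre at $0$ in $CC(f)$. The functional $\mu$ is linear, and it is multiplicative on external products.

For a generic linear form $\xi$, a small ball $B$ about $0$, and a sufficiently small $t\ne0$, we have [BLS]
$$\mu(f)=f(0)-\int_{B\cap\xi^{-1}(t)}f\,d\chi .\tag{11}$$
The multiplicity in the proposition is $|\mu(I_{\mathfrak n}|_{S_k})|$, where $S_k$ is a normal slice to $O_{k\mathfrak m}$.

*The slice.* The nonzero $\operatorname{Ext}^1$ groups between the four summands of $\mathfrak m$ are one-dimensional. They form the square
$$[1,2]\to[2,4]\to[4,5],\qquad[1,2]\to[3,3]\to[4,5].$$
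So there is a linear normal slice $S_1\cong\mathbb C^4$ at $\mathfrak m$ that is stable under the torus scaling the four summands.

At $k\mathfrak m$ we take $S_k=S_1\otimes\operatorname{Mat}_k$. This is the space of representations of the square with dimension $k$ at each vertex. The function $I_{\mathfrak n}|_{S_k}$ is invariant under $GL_k^4$.

*The case $k=1$.* We claim that $\mu(I_{\mathfrak n}|_{S_1})=\delta_{\mathfrak n,\mathfrak m}$. This is clear if $\mathfrak n=\mathfrak m$ or if $O_{\mathfrak m}\not\subset\overline O_{\mathfrak n}$.

Otherwise, near $0$, the restricted sheaf is the sum of the IC sheaves of the components of $\overline O_{\mathfrak n}\cap S_1$. These components are torus-stable and have positive dimension. Each is therefore a coordinate subspace or a quadric cone $x_1x_2=\theta x_3x_4$ with $\theta\ne0$.

For a subspace, (11) gives $1-1=0$. For the cone, the IC stalk at the vertex has dimension $2$, and the Milnor fibre of $\xi$ is homotopy equivalent to $S^2$. So (11) gives $2-2=0$. This proves the claim.

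*Localization.* A generic covector on $S_k$ is $GL_k^4$-conjugate to a quadruple of diagonal matrices: reduce three of the matrices to the identity and diagonalize the fourth. So we can choose a diagonal $\xi$ that is generic both for $I_{\mathfrak n}|_{S_k}$ and for its restriction to the subspace $S_1^k$ of diagonal quadruples.

The compact torus $U(1)^k$ acts on $S_k$ by simultaneous conjugation. It preserves $\xi$, the ball and the function, and its fixed locus is $S_1^k$. Orbits of positive dimension contribute zero to an Euler integral. Hence (11) gives
$$\mu(I_{\mathfrak n}|_{S_k})=\mu(I_{\mathfrak n}|_{S_1^k}).$$

A point of $S_1^k$ is a direct sum of $k$ representations belonging to $S_1$. By Zelevinsky's formula,
$$I_{\mathfrak n}|_{S_1^k}=\sum_{\mathfrak n_1,\dots,\mathfrak n_k}[Z(\mathfrak n_1)\cdots Z(\mathfrak n_k):Z(\mathfrak n)]\;\;I_{\mathfrak n_1}|_{S_1}\boxtimes\dots\boxtimes I_{\mathfrak n_k}|_{S_1}.$$
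Apply $\mu$. By the case $k=1$, only the term $\mathfrak n_1=\dots=\mathfrak n_k=\mathfrak m$ survives. ∎

### Proof of Theorem 4

Write $Z(\mathfrak m)^2=A+A'$, with $A$ and $A'$ simple classes. Products of simple classes are nonzero and effective. By the binomial theorem, some simple class occurs in $Z(\mathfrak m)^{2j}=(A+A')^j$ with multiplicity at least $\binom j{\lfloor j/2\rfloor}$.

The multisegment $2j\,\mathfrak m$ has total dimension $N=16j$. Microlocal multiplicities do not depend on the smooth ambient variety, and they are preserved by smooth pullback. So Proposition 9 and the Zelevinsky embedding give $y,w\in S_N$ with
$$m_{y,w}\ge\binom j{\lfloor j/2\rfloor}.$$

Take one block, with $a_i=i$ and $b_i=2N+1-i$. Then $(a,b)$ is strict, and every $M_v$ is nonzero because $n\ge2N$. By Proposition 8, $L_w$ has the required property. ∎
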